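\documentclass[10pt]{amsart}
\usepackage{amssymb}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}
\newcommand{\ptl}{\partial}\newcommand{\rr}{\mathbb R}\newcommand{\esf}{\mathbb S}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathcal N}\newcommand{\D}{\mathcal D}\newcommand{\G}{\mathcal G}
\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}\newcommand{\vp}{\varphi}\newcommand{\vt}{\vartheta}
\newcommand{\vs}{\varsigma}\newcommand{\vr}{\varrho}\newcommand{\kb}{\bar k}
\newcommand{\av}[1]{\langle #1\rangle}\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\intt}{int}\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
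\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The convex body isoperimetric conjecture in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n\ge n_0$, the least relative perimeter needed to enclose a given volume in a convex body of $\rr^n$ does not exceed the one needed in the ball with the same total volume. The dimension $n_0$ is independent of the body and of the enclosed volume, no regularity or symmetry is assumed, and equality at a single volume characterizes the ball.
\end{abstract}
\maketitle

\section{Introduction}

Let $C\subset\rr^n$ be a \emph{convex body}, that is, a compact convex set with non-empty interior. Its \emph{isoperimetric profile} $I_C(v)$ is the least perimeter, relative to $\intt C$, of a subset of $C$ of volume $v$. The profile is concave. This is due to Sternberg and Zumbrun \cite{SZ} for smooth bodies, see also Kuwert \cite{Ku}, and to E.~Milman \cite{Mi} in general. Ritor\'e and Vernadakis \cite{RV} studied it without regularity assumptions, and bounded it from above by the profile of the smallest tangent cone of $C$. Their bound is asymptotically sharp as $v\to0$.

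The \emph{convex body isoperimetric conjecture} predicts the optimal upper bound at every volume: among convex bodies of given volume, the ball should have the largest profile. The planar statement is attributed to Wichiramala, see \cite{WW}, and the general one is discussed by Morgan \cite{Mo}. In the plane, Esposito, Ferone, Kawohl, Nitsch and Trombetti \cite{EF} proved it for half of the area, Berry et al.\ \cite{BB} for regular polygons, and Wang and Wang \cite{WW} for a class of doubly symmetric domains and for perturbations of the disk. In higher dimensions, Fall's expansion \cite{Fa} reduces the case of a fixed smooth body and $v\to 0$ to a classical fact: a convex body with mean curvature at most one has at least the volume of the unit ball. We know of no dimension $n\ge3$ in which the conjecture had been established.

\begin{theorem}\label{main}
There is $n_0$ such that, if $n\ge n_0$, $C\subset\rr^n$ is a convex body and $B$ is a ball with $|B|=|C|$, then
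\[
I_C(v)\le I_B(v)\qquad\text{for all } 0<v<|C|.
\]
If equality holds for some such $v$, then $C$ is a ball.
\end{theorem}

We do not compute $n_0$, and the proof does not apply in low dimensions. The main point is that $n_0$ does not depend on $v/|C|$. Optimal caps of the unit ball with bounded radius enclose an exponentially small fraction of its volume, so Gaussian approximation does not reach them. Moreover, there may be deformations of the ball for which the first variation vanishes on every optimal cap, as observed in the plane in \cite{WW}. All errors must therefore be controlled by second order quantities.

Suppose that $I_C(v)\ge I_B(v)$. Let $r$ be the radius of the optimal caps of $B$, and let $K$ be the convex body bounded by the centers of the balls of radius $r$ that cut the volume $v$ from $C$. We show in Theorem~\ref{thm:curv} that the average mean curvature of $\ptl K$ is at most its value for $C=B$, with a remainder measuring the local deviation of $C$ from a ball. By the Alexandrov--Fenchel inequalities, $\ptl K$ has at least the area that it has for $C=B$. A stability estimate and a flux inequality then give the opposite bound. When $r$ is larger than about $\sqrt n$ we use instead a direct averaging argument.

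Section~2 fixes the notation. Section~3 contains pointwise estimates for the caps and Section~4 the integral ones. The shape of $K$ is studied in Section~5. Sections~6 and 7 prove Theorem~\ref{main} for small and for large volumes, respectively.

\section{Preliminaries}

Throughout, $n$ is large, $m=n-1$, $B$ and $B^m$ are the unit balls of $\rr^n$ and $\rr^m$, and $|\cdot|$ also denotes volume or area. A small absolute constant $\kappa>0$ will be fixed in Section~7. We write $a\lesssim b$ or $a=O(b)$ for a bound with a constant independent of $n$, $C$ and $v$, and $a\approx b$ for a two-sided one. We write $a\prec b$ or $a=\tO(b)$ if a fixed power of $\log n$ is also allowed, and $\ell$ denotes such a power. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$. A small circle denotes the traceless part, and $(a\otimes a')\xi=(a'\cdot\xi)a$. Put $\Xi(t)=\min\{t^2,t\}$.

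We use the basic theory of mixed volumes \cite{Sc} and of log-concave measures \cite{BG}, together with the following results.

\smallskip
(a) $I_C$ is concave and symmetric about $|C|/2$, and $I_C(0)=0$ \cite[\S6]{Mi}.

(b) For $v<|B|/2$, the lenses $B\cap B(R\theta,r)$, with $|\theta|=1$ and $R^2=1+r^2$, are isoperimetric in $B$. For $v=|B|/2$ half-balls are, and we set $R=r=\infty$ \cite{BS}.

(c) The Cheeger constant of the uniform probability on a convex body satisfies $\Ch\gtrsim\operatorname{Var}(|y-x|^2)^{-1/4}$ for every $x$ \cite{Bo}, and $\Ch\gtrsim(\|\Cov\|\log n)^{-1/2}$ \cite{Kl}. (The logarithm has since been removed, see \cite{BKL}. We do not need this.) If $f$ is $1$-Lipschitz and $t$ is at least its median, then $\PP(f>t+t')\le\exp(-t'\Ch)\PP(f>t)$. For locally Lipschitz $f$ with median or mean zero, $\E\,\Xi(\Ch|f|)\lesssim\E\,\Xi(|\nabla f|)$ \cite{BH}. Averaging over Gaussian linear functionals extends this to vector valued $f$ of mean zero, with $\|Df\|_2$ on the right.

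(d) If $f$ is a polynomial of degree at most $3$ on a convex body, then $\|f\|_{L^p}\lesssim p^3\operatorname{median}|f|$ \cite{CW}. A spherical harmonic of degree $j$ satisfies $\|f\|_{L^p}\le p^{j/2}\|f\|_{L^2}$ for $p\ge2$ \cite{Be}.
\smallskip

By scaling and (a), it is enough to show that $C$ is a ball whenever
\begin{equation}\label{hyp}
|C|=|B|,\qquad 0<v\le|B|/2,\qquad I_C(v)\ge A:=I_B(v).
\end{equation}
Until the end of Section~6 we assume \eqref{hyp} and $R\le n^{1/2-\kappa}$. Put
\[
\rho=r/R,\qquad \kb=r^2/n,\qquad h=\min\{1/n,\,r/\sqrt n\},\qquad \eta=n^{-\kappa/2}.
\]
Given a point $x$ and a unit vector $\theta$, let $z=x-R\theta$, and define on $B(x,r)$ the following functions of $y$:
\[
w=x-y,\quad p=w\cdot\theta,\quad \tau=p\theta-w,\quad k=\tfrac12(r^2-|w|^2),\quad q=\tfrac12(|y-z|^2-1).
\]
Then $\tau\perp\theta$, $|\tau|\le\rho|y-z|$, and
\begin{equation}\label{alg}
\begin{gathered}
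q=r^2-Rp-k,\qquad R(R-p)=1+q+k,\\
R^2|\tau|^2=r^2-2k-k^2+q(2r^2-2k-q).
\end{gathered}
\end{equation}
On $\ptl B(x,r)$ we have $|\tau|^2=\rho^2T$, where $T=1+2q-q^2/r^2$. The \emph{model lens} is $B(x,r)\cap B(z,1)$. Let $\PP^0$ and $\PP^0_S$ be the uniform probabilities on it and on its cap $\ptl B(x,r)\cap B(z,1)$. Let $A_1=|B(x,r)\cap\ptl B(z,1)|$, $e_0=\E^0p$ and $\la_0=A/(rv)$.

\begin{lemma}\label{lem:model}
We have $A\approx n|B^m|\rho^{m-1}h$, $A_1\approx R|B^m|\rho^m$, $v\approx A_1h$, and
\[
0<\la_0r^2/n-1\lesssim \kb/(nh)=o(1),\quad \E^0k\approx\kb,\quad Re_0\approx\kb/h,\quad \E^0q^2\lesssim1/n.
\]
Decompose the measure $dy/v$ on $B(x,r)$ along the rays from $z$, and the area of $\ptl B(x,r)\cap\{p\ge0\}$ divided by $A$ along the meridians, in both cases with the uniform probability on the set of curves. On each curve, $q$ has density $O(\exp(nq_+)/h)$.
\end{lemma}

\begin{proof}
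On $\ptl B(x,r)$ the area density of $q$ is $|\esf^{m-1}|\rho^{m-1}T^{(m-2)/2}$. On $B(x,r)\cap\ptl B(z,1)$ that of $k$ is $|\esf^{m-1}|\rho^{m-2}R^{-1}(1-(2k+k^2)/r^2)^{(m-2)/2}$. For $q<0$ and $k>0$ they decay on the scales $h$ and $\kb$. This gives $A$ and $A_1$, and $\int k^j\approx A_1\kb^j$ on the second surface. The divergence theorem for $y-x$, $k\theta$ and $k(y-x)$ gives
\[
nv=rA-\int k,\qquad Rve_0=\int k(1+k),\qquad (n+2)v\,\E^0k=r^2v-\int k^2.
\]
On a ray, the density of $q$ is $(A_1/v)(1+2q)^{(m-1)/2}$, and $|q|\le2r$ on the lens. All the statements follow.
\end{proof}

The following consequences will be used without comment:
\[
e_0\approx\frac{r^2}{R}+\frac r{\sqrt n},\qquad \frac{e_0^2}{\rho^2}\approx\frac{Re_0}{nh},\qquad \frac R{\sqrt n}\le\eta^2,\qquad \frac{R^2r}{ne_0}\lesssim\eta^2 .
\]

\section{Spherical caps of prescribed volume}

The function $F(x)=|C\cap B(x,r)|$ is log-concave. For $x\in C$, the cone from $x$ over $C\cap\ptl B(x,r)$ lies in $C$, so $I_C(F(x))\le nF(x)/r$. On the other hand, $I_C(v')\ge Av'/v>nv'/r$ for $0<v'\le v$. Hence $F>v$ on $C$. Thus $K=\{F\ge v\}$ is a convex body with $C\subset\intt K$, and $F=v$ on $\ptl K$. We denote by $\nu$ its outer normal and by $\av{\cdot}$ the average over $\ptl K$.

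Fix $x\in\ptl K$ with $|\ptl C\cap\ptl B(x,r)|=0$. This excludes only countably many points. Let $E=C\cap B(x,r)$ and $S=\intt C\cap\ptl B(x,r)$, with uniform probabilities $\PP$, $\PP_S$ and expectations $\E$, $\E_S$. By \eqref{hyp},
\[
\La:=|S|/A\ge1,\qquad \la:=\La\la_0=|S|/(rv)>n/r^2 .
\]
Let $b$ be the barycenter of $E$ and write $x-b=e\theta$, with $e>0$ and $|\theta|=1$. The functions of Section~2 and the model lens always refer to this pair $(x,\theta)$. The log-concave function $G(x)=\int_Ck_+\,dy$ is of class $C^{1,1}$, and at our point
\begin{equation}\label{DG}
\nabla G=-ve\theta,\qquad D^2G=v(\la\E_S[w\otimes w]-I),\qquad \nabla F=-v\la\E_Sw .
\end{equation}

\begin{lemma}\label{lem:conc}\mbox{}
\begin{enumerate}
\item $\PP(k>t)\le\exp(-\la t)$, $\Ch(E)\gtrsim\sqrt n/r$, and $\la\E_S[\tau\otimes\tau]\le I$. Moreover $p\ge0$, and so $q\le r^2$, on $E$.
\item $\La\lesssim R^2$, $\E_Sp^2\prec e^2$, and $e\succ r/\sqrt n$.
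\item If $f$ is $1$-Lipschitz, then $|f-\E f|\prec r/\sqrt n$ outside a set of probability $n^{-100}$ for both $\PP$ and $\PP_S$, and $|\E_Sf-\E f|\prec e/\sqrt n$. For a $1$-Lipschitz function of $q$ the same bounds hold with an extra factor $1+\E|y-z|$. If $f$ is $1$-Lipschitz and affine, then $|\E_Sf-\E f|\prec e^2/(r\sqrt n)$.
\item $\E_Sf^2\prec\E f^2$ for homogeneous polynomials $f(\tau)$ of degree at most $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $|C\cap B(x,t)|^{1/n}$ is concave in $t$ on its support. So, for $t\le r$,
\[
|C\cap B(x,t)|\le v\big(1-(r-t)\la r/n\big)_+^n\le v(t/r)^n.
\]
This gives the tail bound for $k$, and $\E k\le r^2/(n+2)$. The bound for $\Ch(E)$ follows from (c). The bound for $\E_S[\tau\otimes\tau]$ says that $D^2G\le0$ on $\theta^\perp$, which holds by log-concavity. For $y^*\in E$, the divergence theorem gives
\[
0\ge\frac1v\int_{\ptl C}k_+\,(y^*-y)\cdot\nu_C=r^2-(n+2)\E k-e\,p(y^*).
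\]
This proves (1).

Write a uniform point of $E$ as $y=b+U(Y-b)$, where $Y\in\ptl E$ and $U^n$ is uniform in $[0,1]$ and independent of $Y$. On $S$, the law of $Y$ is $\frac\la n(r^2-ep)\,\PP_S$. Since $v\ge n^{-O(1)}|\rho B|$, we have $2(r^2-ep)\ge r^2-e^2\ge\E|y-b|^2\gtrsim\rho^2$. Therefore
\begin{equation}\label{dom}
\La\,\PP_S\lesssim R^2\operatorname{law}(Y),\qquad (1-ep/r^2)\,\PP_S\le\operatorname{law}(Y).
\end{equation}
With probability at least $1/2$ we have $1-U\le1/n$, and then $|Y-y|\le2r/n$ and $p(Y)\le2p(y)$. So the tail bounds given by (c) and (d) for Lipschitz functions, for $p$, and for homogeneous polynomials in $y-b$ pass to $Y$. They then pass to $\PP_S$ at the cost of a factor $R^2\le n$. This proves (4), the tail bounds in (3), and $\E_Sp^2\prec e^2$. By (1), $\E_Sp^2\ge r^2-m/\la\ge r^2/n$, and (2) follows.

By \eqref{dom}, the total variation distance between $\PP_S$ and the law of $Y$ is $\tO(e^2/r^2)$. Hence $|\E_Sf-\E f(Y)|\prec e^2/(r\sqrt n)$. Finally, $\E f(Y)-\E f$ is $O(r/n)$, and vanishes for affine $f$. Functions of $q$ are treated in the same way, using the concentration of $|y-z|$.
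\end{proof}

Write $\nu=\beta(\theta+Z)$, with $Z\perp\theta$ and $\beta=(1+|Z|^2)^{-1/2}$. Since $\nu$ is parallel to $\E_Sw$,
\begin{equation}\label{Z}
\E_S[\tau+pZ]=0,\qquad \E_Sp=(1+o(1))e,\qquad |Z|\prec e/(r\sqrt n)\le n^{-1/2}.
\end{equation}
For $\xi\perp\theta$, let $\ptl_\xi$ be the derivative with respect to $x$ in the direction $\xi-(Z\cdot\xi)\theta$, which is tangent to $\ptl K$. Derivatives of vectors are always projected onto $\theta^\perp$. Put $W\xi=\ptl_\xi\theta$ and $H=R\tr W/m$. For $C=B$ we have $Z=0$, $W=I/R$ and $H=1$. In general, by \eqref{DG},
\begin{equation}\label{W}
eW=I-\la\E_S[\tau\otimes(\tau+pZ)].
\end{equation}
For fixed $y$, and for a function $f$ of $x$ and $y$,
\begin{equation}\label{der}
\begin{gathered}
\ptl_\xi k=(\tau+pZ)\cdot\xi,\qquad \ptl_\xi p=-Z\cdot\xi-\tau\cdot W\xi,\qquad \ptl_\xi\tau=pW\xi-\xi,\\
\ptl_\xi q=\tau\cdot(RW-I)\xi+(R-p)Z\cdot\xi,\\
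\ptl_\xi\E f=\E\,\ptl_\xi f+\la\E_S[f\,(\tau+pZ)\cdot\xi].
\end{gathered}
\end{equation}
We compare $E$ with the model lens through the signed measures
\[
\mu=\PP-\PP^0,\qquad \mu_S=\La\PP_S-\PP_S^0,\qquad \omega=\frac{\mu}{Re_0},\qquad \sigma=\frac{\la_0r^2}{m}\,\frac{\mu_S}{Re_0}.
\]
All four have the sign of $q$, and $\la_0r^2/m\in[1,2]$. Also $\omega(1)=0$ and $\sigma(1)\approx(\La-1)/(Re_0)$. As $q\le r^2$, the non-negative quantities $\sigma(1)$, $\sigma(q)$ and $|\sigma|(q^2)/r^2$ are at most $\sigma(T)$. Put
\[
u=\omega(q)\ge0,\qquad d=\omega(k)=O(h),\qquad \Upsilon=|Z|\,|\sigma(pτ)|/\rho^2 .
\]
Subtracting from \eqref{alg}, and from the trace of \eqref{W}, the same formulas for the ball, we get
\begin{equation}\label{H}
e=e_0(1-u-d),\qquad \frac e{e_0}(H-1)=u+d-\sigma(T)-\frac{Z\cdot\sigma(p\tau)}{\rho^2}.
\end{equation}
In particular $e\lesssim e_0$ and $u\lesssim1$. The non-negative matrix $I-\la\E_S[\tau\otimes\tau]$ has trace $(me_0/R)(1-\sigma(T))$, so $\sigma(T)\le1$.

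\begin{lemma}\label{lem:Y}
For $\eta\le\eps\le1$ we have $\Upsilon\prec\eps\sigma(T)+|Z|^2/\eps$. Moreover
\[
\|W\|_1\prec\frac{ne_0}{Re},\qquad \|W\|\prec\min\Big\{\frac1e+\frac{\sqrt\La}{r},\frac nR\Big\},\qquad R\|W\||Z|\prec1 .
\]
\end{lemma}

\begin{proof}
On the sphere, $p=(r^2-q)/R$. By \eqref{Z}, the constant term contributes to $\Upsilon$ at most $O(\La|Z|^2)\prec|Z|^2+\eta^4\sigma(1)$. For a suitable unit vector $a$, the other term contributes at most
\[
\frac{|Z|}{r\rho}\,|\sigma|(|q||a\cdot\tau|)\le\eps\sigma(T)+\frac{|Z|^2}{\eps\rho^2}\,|\sigma|\big((a\cdot\tau)^2\big).
\]
If $r\ge n^{-1/2}$, Lemma~\ref{lem:conc}(1) gives $|\sigma|((a\cdot\tau)^2)\le2R\rho^2/(me_0)\lesssim\rho^2$, as required.

Let $r<n^{-1/2}$, so that $e_0\approx h$. The positive part of $\sigma$ lives on $\{0\le q\le r^2\}$, and $\sigma(1)\ge0$. Lemma~\ref{lem:model} then gives $|\sigma|(1)\lesssim r^2/h^2=n$, whence $|Z|\prec nr$. The set where $|a\cdot\tau|\le\ell|\tau|/\sqrt n$ contributes $\tO(r^2)$ to $|\sigma|((a\cdot\tau)^2)$. The remaining meridians have probability at most $n^{-20}$, so their part with $|q|\le n^{10}r^2$ contributes $O(r^2)$. The set $\{|q|>n^{10}r^2\}$ contributes at most $n^{-20}\sigma(T)$. This proves the first claim.

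By \eqref{W}, $\|W\|_1\le(me_0/Re)(1+\Upsilon)$ and $e\|W\|\le1+|Z|(\la\E_Sp^2)^{1/2}$. The other claims follow from Lemma~\ref{lem:conc}(2) and \eqref{Z}. For the last two bounds, use the first inequality if $r<n^{-1/2}$ and the second otherwise.
\end{proof}

Let $\vp_*(q)=q-q_+^2/r^2$. This function has the sign of $q$ on $E$, but it vanishes at $q=r^2$.

\begin{lemma}\label{lem:nondeg}
If $e\succ e_0$, then $u\prec\omega(\vp_*)$.
\end{lemma}

\begin{proof}
Only the set $E_1=E\cap\{q\ge r^2/2\}$ needs attention. By Gr\"unbaum's and Markov's inequalities, $E_2=E\cap\{e\le p\le4e\}$ has probability $\gtrsim1$. Let $t=cr^2/(Re+r^2)$, with $c$ a small constant, and $E_3=(1-t)E_1+tE_2\subset E$. By the Brunn--Minkowski inequality, $|E_3|\gtrsim|E_1|$. On $E_3$ we have $r^2-q\ge tRe\succ r^2$. Since $q\ge-4Re$ on $E_2$ and $D^2q=I$, we also have $q\ge(1-t)r^2/2-4tRe-2tr^2\ge r^2/4$ there. So $\vp_*\succ r^2$ on $E_3$, and $\int_{E_1}q\prec\int_{E_3}\vp_*$.
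\end{proof}

\begin{proposition}\label{prp:far}
If $u\ge\eta/R^2$, then $1-H/\beta\succ u+\sigma(T)$. At every point, $(H-1)_+\prec\eta$.
\end{proposition}

\begin{proof}
Suppose first that $e\le e_0/\ell$, with $\ell$ a large power of $\log n$. Then $e_0\approx r^2/R$, by Lemma~\ref{lem:conc}(2). Since $\la>n/r^2$,
\[
e\tr W=m-\la\big(r^2-\E_S[p(p-Z\cdot\tau)]\big)\le\tO(ne^2/r^2).
\]
So $H\le1/2$, and we are done.

Otherwise, apply Lemma~\ref{lem:conc}(3) to $f=q+\vp_*$, for both $C$ and $B$. The errors are $\tO(e_0(1+Re_0u)/\sqrt n)=\tO(\eta Re_0u)$. In particular $\E_Sf\ge-o(1)$, so that
\[
\sigma(T)\ge\sigma(1)+\sigma(f)\ge\sigma(1)+\frac{\E_Sf-\E^0_Sf-o(1)(\La-1)}{Re_0}\ge u+\omega(\vp_*)-\tO(\eta u).
\]
By Lemma~\ref{lem:nondeg}, $\sigma(T)-u\succ u+\sigma(T)$. The terms $d$, $|Z|^2$ and $\Upsilon$ are $\tO(\eta(u+\sigma(T)))$, by Lemma~\ref{lem:Y} with $\eps=\eta$. Now use \eqref{H}. When $u\le\eta/R^2$, the last claim follows directly from \eqref{H} and Lemma~\ref{lem:Y}.
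\end{proof}

\section{The mean curvature of the body of centers}

On the set $\N=\{u\le2\eta/R^2\}\subset\ptl K$, where $e\approx e_0$, we have to integrate. The remainder in our estimates will be
\[
g=\sigma(T)+\omega(q(1+k))\ \text{ on }\N,\qquad g=1-H/\beta\ \text{ outside }\N.
\]
The tail bound for $k$ gives $\omega(qk)\le u+n^{-100}$. So Proposition~\ref{prp:far} shows that $1-H/\beta\succ g\succ u$ wherever $u\ge\eta/R^2$. On $\N$ we define
\[
\vt^2=\min\Big\{1,\frac{\mu(q)+\mu_S(q)}h\Big\},\qquad \vs=\frac{1+\mu(q)/h}{n},\qquad \de=\frac{\rho\vt\sqrt\vs}{e_0}.
\]

\begin{lemma}\label{lem:mom}
The following holds on $\N$.
\begin{enumerate}
\item $\vs\lesssim\eta$, $u\lesssim\de^2$, $\La\de^2\lesssim g$, and $\sigma(q)\prec\La\eta/R^2$.
\item $\PP(q>1)+\PP_S(q>1)\le n^{-100}u$, and both vanish if $r\le1$.
\item Let $Q(\tau)$ be the polynomial defined by a traceless symmetric tensor on $\theta^\perp$ of order $0\le j\le3$ and unit norm. For $i=0,1,2$,
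\[
|\mu|(k^i|Q|)\prec\kb^i\rho^j\vt\vs^{j/2},\qquad |\mu_S|(|Q|)\prec\La\rho^j\vt\vs^{j/2}.
\]
\item $|Z|\prec\de$, $|d|\prec h\vt\lesssim\eta^2\de$, and $H-1=d+\tO(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The definitions give $\vs\lesssim\eta$, $u\lesssim\de^2\lesssim u+\sigma(q)$ and $(\La-1)\de^2\lesssim\sigma(1)$. Also $\mu_S(q)\le\La(\E_Sq-\E_S^0q)\prec\La(\mu(q)+e_0/\sqrt n)$, by Lemma~\ref{lem:conc}(3).

(2) We have $\PP(q>1/4)\le4Re_0u=o(1)$. Applying (c) to $|y-z|$ gives $\PP(q>1/2)\le\exp(-cn^\kappa)\PP(q>1/4)$. This bound passes to $\PP_S(q>1)$ by \eqref{dom}.

(3) Let $t=4n\vs$. Then $\PP(q>th)\le1/4$. On $\{q\le th\}$ we have $|\tau|\lesssim\rho$, and the law of $\tau/|\tau|$ has density at most $\exp(O(t))$, by Lemma~\ref{lem:model}. On the unit sphere $\|Q\|_{L^2}\lesssim n^{-j/2}$. Hence (d) shows that the median of $|Q|$ under $\PP$ is $O(\rho^j\vs^{j/2})$, and so is its $L^4$ norm. Together with Lemma~\ref{lem:conc}, this bounds the $L^2$ norms of $k^iQ$ for $\PP$, $\PP_S$, $\PP^0$ and $\PP_S^0$ by $\tO(\kb^i\rho^j\vs^{j/2})$. The case $\vt=1$ follows.

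Let $\vt<1$. The set $\{q>h\}$ has mass at most $\vt^2$ for $\mu$ and $\mu_S$, and there we use the Cauchy--Schwarz inequality. On $\{q\le h\}$ we use the decomposition of Lemma~\ref{lem:model}. Since $q$ has density $O(1/h)$, the mass $M$ of $|\mu|$ or $|\mu_S|$ on a curve satisfies $M^2\lesssim h^{-1}\int|q|$, the integral being taken against the same measure. So the mean of $M^2$ over the curves is $O(\vt^2)$. On this part of a curve, $k^i|Q|$ is at most a constant times its value at $q=0$. Apply the Cauchy--Schwarz inequality again.

(4) This follows from (3), \eqref{Z}, \eqref{H} and Lemma~\ref{lem:Y}.
\end{proof}

By (2) we may discard the set $\{q>1\}$ in all error terms on $\N$. On its complement, $|y-z|\lesssim1$ and $|\tau|\lesssim\rho$. We write $f_1\cong f_2$ if $|\av{f_1-f_2}|\prec\sqrt\eta\,\av g$.

Let $X\perp\theta$ be a Lipschitz field on $\ptl K$. Stokes' theorem for the form $\det(\theta,X,dx,\dots,dx)$ reads
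\begin{equation}\label{div}
\big\langle\beta\,(\tr\ptl X-(Z\cdot X)\tr W+Z\cdot WX)\big\rangle=0.
\end{equation}
We localize to $\N$ with $\chi=\min\{1,(2-R^2u/\eta)_+\}$. By \eqref{der}, \eqref{Z} and Lemma~\ref{lem:conc}(3), the vector $\ptl\E q=(R-e)Z+\la\E_S[(q-\E q)(\tau+pZ)]$ has length $\tO(\La)$. Hence
\begin{equation}\label{chi}
|\ptl\chi|\prec\La R/(\eta e_0).
\end{equation}
In the next two lemmas the factor $\beta=1-O(|Z|^2)$ multiplies terms of size $\tO(|d|+g)$, and can be dropped.

\begin{lemma}\label{lem:d}
We have $-O(\av g)\le\av{\chi d}\le\tO(\sqrt\eta\av g)$ and $n\chi d^2\cong0$.
\end{lemma}

\begin{proof}
Let
\[
\Phi_1(k)=\frac m2\int_0^1t^{m/2-1}\big(R^2(1-t)+t(1+k)^2\big)^{-1/2}dt,\qquad \Phi=\frac1m\Big(\frac{\Phi_1}{\Phi_1(0)}-1\Big).
\]
Integration by parts gives $(r^2-2k-k^2)\Phi_1'-m(1+k)\Phi_1=-m$. Also $-1\le\Phi_1'\le0$ and $\Phi_1(0)=1-O(\kb)$. Hence $|m\Phi'|\le2$, $0\le-m\Phi\le2k$, and
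\[
(r^2-2k-k^2)\Phi'-m(1+k)\Phi=k+\text{constant}.
\]
Take $X=\E[\Phi(k)\tau]$, so that $|X|\prec\kb e_0\de/n$, and let $\Theta=\E[m\Phi p]/e_0=O(\kb)$. Using \eqref{der} and \eqref{alg}, and subtracting the same formula for the ball, where $X=0$, we obtain
\begin{align*}
\frac R{e_0}\tr\ptl X&=d+\omega\big(q[(2r^2-2k-q)\Phi'-m\Phi]\big)+(H-1)\Theta+R^2Z\cdot\omega(\Phi'p\tau)\\
&=(1+\Theta)d+\omega(-m\Phi q)+\tO(\eta g).
\end{align*}
Here the term containing $Z$ is $\tO(\de^2Rr/n)$.

Let $\psi=1$ or $\psi=\mu(k)/\kb$. Then $|\psi|\lesssim1$ and $|\ptl\psi|\prec e_0\de/\kb$, because $\ptl\E k=eZ$. By \eqref{der} and Lemmas~\ref{lem:Y} and \ref{lem:mom}, also $|\ptl\Theta|\prec r\de\lesssim e_0\de/\kb$. Apply \eqref{div} to $(R/e_0)\chi\psi X/(1+\Theta)$. The terms containing $W$ are $\tO(\kb\de^2)$. Those containing $\ptl\psi$ or $\ptl\Theta$ are $\tO(\de^2Re_0/n)$. The one containing $\ptl\chi$ lives where $\de\gtrsim\sqrt\eta/R$, so it is $\tO(\La\de^2\eta^{-3/2}R^4/n^2)$. Thus
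\[
\chi\psi\Big(d+\frac{\omega(-m\Phi q)}{1+\Theta}\Big)\cong0 .
\]
As $0\le\omega(-m\Phi q)\le2\omega(qk)\le 2g$, the choice $\psi=1$ gives the first claim. For the second choice, $\psi d\gtrsim nd^2$ and $|\psi|\prec\min\{1,n\sqrt g\}$. The part of $\omega(qk)$ where $k\le\eta$ is at most $\eta g$, and the rest is at most $\min\{g,n^{-100}\}$. So $\chi|\psi|\omega(qk)\cong0$, and the second claim follows.
\end{proof}

The next identity compares the deviation from the model on $S$ with that in $E$.

\begin{lemma}\label{lem:wet}
Let $\vp(q)$ be of class $C^1$ on $[-\frac12,r^2]$, with $\vp(0)=0$ and $|\vp'|\lesssim1$. Then $\chi\,\sigma(\vp T)\cong\chi\,\omega(\vp\,(1+q+k))$.
\end{lemma}

\begin{proof}
Take $X=R\,\E[\vp\tau]/(me_0)$, so that $|X|\lesssim Rru/n$. As before,
\begin{align*}
\tr\ptl X={}&\sigma(\vp T)-\omega(\vp\,(1+q+k))+(H-1)a+\frac{Z\cdot\sigma(\vp p\tau)}{\rho^2}\\
&+\frac{R^2}m\,Z\cdot\omega(\vp'(R-p)\tau)+\frac{R^3}m\,\omega(\vp'\,\tau\cdot W^\circ\tau),
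\end{align*}
where $a=\E[\vp p+R\vp'|\tau|^2/m]/e_0$. The value of $a$ for the ball is a constant $a_0=O(n^{-1/2})$, and $|a-a_0|\prec Rru+h\vt$. So $\chi(H-1)a\cong a_0\chi d\cong0$, by Lemmas~\ref{lem:mom}(4) and \ref{lem:d}.

The two terms containing $Z$ are $O(R|Z|\sigma(q))$ and $\tO(R\de^2/n)$. By \eqref{W} and Lemma~\ref{lem:mom}(3), $R\|W^\circ\|_2\prec n\La\vt\vs/(Re_0)+n\Upsilon$. So the last term is $\tO(\vs(\La\de^2+g))$. Now apply \eqref{div} to $\chi X$. The remaining errors are $|Z||X|\|W\|_1\prec\eta^2u$ and $|\ptl\chi||X|\prec\eta\La u$.
\end{proof}

The pointwise bound $|Z|^2\prec g$ is not sufficient for us. We improve it on average by writing $Z$ approximately as a divergence.

\begin{lemma}\label{lem:Z}
$|Z|^2\cong0$.
\end{lemma}

\begin{proof}
Let $X\perp\theta$ be Lipschitz and $M=\ptl X$. Apply Stokes' theorem to $\det(\theta,X,dX,dx,\dots,dx)$ and expand the determinants along $\theta$. The $\theta$-components of $dX$ and $dx$ are $-X\cdot W\xi$ and $-Z\cdot\xi$. We get
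\begin{multline}\label{null}
\big\langle\beta((\tr M)^2-\tr (M^2))\big\rangle\\
\lesssim\big\langle\|W\|_1\|W\||X|^2+\|W\|_1|Z||X|(|\tr M|+\|M\|_2)\big\rangle .
\end{multline}
Let $\psi=\chi$ if $r<1$, and $\psi=\chi\,\E k/\E^0k$ if $r\ge1$. By Lemma~\ref{lem:conc}, $\psi\La\lesssim1$. Moreover $|\ptl\psi|\prec R/(\eta e_0)+\sqrt n/R$. Let
\[
L=\frac{\E[(\tau\otimes\tau)^\circ]}{\la_0\rho^2e_0},\qquad\text{so that}\qquad \|L\|_2\prec\frac{Rr\de}n .
\]
We extend $L$ by $L\theta=0$, and add up \eqref{null} for the fields $X_a=\psi La$, with $a$ in an orthonormal basis of $\rr^n$. The sum of the integrands in Stokes' formula does not depend on the basis, so at each point we may take one containing $\theta$. We have $X_\theta=0$ and $\|M_\theta\|_2=\psi\|LW\|_2\prec\eta\sqrt g$. For $a\perp\theta$, put $V=\E[p\tau]=-\mu((q+k)\tau)/R$. Then
\begin{multline*}
M_a\xi=\frac{\psi\La}{\rho^2e_0}\E_S[(\tau\cdot\xi)(\tau\otimes\tau)^\circ]a+\frac{\psi\La\,Z\cdot\xi}{\rho^2e_0}\E_S[p(\tau\otimes\tau)^\circ]a\\
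+\frac{\psi}{\la_0\rho^2e_0}(W\xi\otimes V+V\otimes W\xi)^\circ a+(\ptl_\xi\psi)La.
\end{multline*}
Consider the traces and Hilbert--Schmidt norms of these four terms, in $\ell^2$ norm with respect to $a$. For the last three they are $\tO(R|Z|\de)$, $\tO(\kb\de+ru)$ and $\tO(\eta\de)$. All of these are $\tO(\sqrt{\eta g})$.

The traces of the first term form the vector $(1-1/m)\psi\mathbf t$, where
\[
\mathbf t=\frac{\La\E_S[T\tau]}{e_0}=-\frac{\La\E_Sp}{e_0}\,Z+\frac{\mu_S((T-1)\tau)}{e_0}.
\]
Since $|T-1|\lesssim|q|/\rho$, the last fraction is $O(R\sigma(q))=\tO(\sqrt{\La\eta g})$. Split the symmetric tensor $\E_S[\tau^{\otimes3}]$ into its trace and traceless parts. Lemma~\ref{lem:mom}(3) then bounds the Hilbert--Schmidt norm of the first term by $O(\psi|\mathbf t|/\sqrt n)+\tO(\vs\de)$.

By Lemma~\ref{lem:Y}, the right-hand sides of \eqref{null} add up to $\tO(\eta\av g)$. Hence $\av{\psi^2|\mathbf t|^2}\prec\eta\av g$, and so $\psi^2|Z|^2\cong0$. Finally, by \eqref{Z},
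\[
|Z|^2\prec\psi^2|Z|^2+n\chi d^2+(1-\chi)/n .
\]
Use Lemma~\ref{lem:d}, and recall that $g\succ\eta/R^2$ where $\chi<1$.
\end{proof}

Let $V_j$ be the mixed volume of $j$ copies of $K$ and $n-j$ copies of $B$, divided by $|B|$. Put
\[
\Omega=V_m/R^m=|\ptl K|/|\ptl(RB)|,\qquad \Delta=(\Omega-1)/n .
\]

\begin{theorem}\label{thm:curv}
We have $1-RV_{m-1}/V_m\succ\av g$. Consequently $\Omega\ge1$, $\av g\prec\Delta$, and $V_j\le\Omega^2R^j$ for $0\le j\le n$.
\end{theorem}

\begin{proof}
By \eqref{H}, Lemma~\ref{lem:Y} with $\eps=\eta^{1/4}$, and Lemmas~\ref{lem:d} and \ref{lem:Z},
\[
\av{\chi(1-H/\beta)}\ge\av{\chi(\sigma(T)-u)}-\tO(\eta^{1/4}\av g).
\]
Let $\vp_1=q/(1+q)$ and $\vp_2=q(1-q/r^2)/(1+q)$. Both have the sign of $q$, and $T=1+\vp_2+\vp_1T$. Lemma~\ref{lem:wet} for $\vp_1$ gives
\[
\chi(\sigma(T)-u)\cong\chi g_1,\qquad g_1:=\sigma(1)+\sigma(\vp_2)+\omega(\vp_1k)\ge0 .
\]
For $q\le1$ we have $|\vp_*|T\lesssim|\vp_2|$. So Lemmas~\ref{lem:nondeg} and \ref{lem:wet} give $\av{\chi u}\prec\av{\chi g_1}+\sqrt\eta\av g$. The same bound then holds for $\av{\chi\sigma(T)}$, and hence for $\av{\chi g}$. Together with Proposition~\ref{prp:far}, this yields $\av{1-H/\beta}\succ\av g$.

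Suppose that $\ptl K$ is smooth, with second fundamental form $\mathrm{II}\ge0$. The tangent field $X=\theta/\beta-\nu$ has divergence $\tr W/\beta-\tr\mathrm{II}-\mathrm{II}(X,X)$. Hence
\[
RV_{m-1}/V_m=R\av{\tr\mathrm{II}}/m\le\av{H/\beta}.
\]
In general, apply this to smooth convex approximations of $K$, keeping the field $\theta=-\nabla G/|\nabla G|$. Its derivative is bounded near $\ptl K$ and continuous outside a countable set, and the normals converge almost everywhere. So the inequality passes to the limit.

By the Alexandrov--Fenchel inequalities, $V_{j-1}/V_j\le V_{m-1}/V_m$ for $j\le m$, and $V_n\le V_m^{n/m}$. Since $V_0=1$, we get $\Omega\ge(RV_{m-1}/V_m)^{-m}$ and the remaining claims.
\end{proof}

\section{The shape of the body of centers}

We begin with a rough bound for the area, which will prevent $K$ from being elongated.

\begin{proposition}\label{prp:area}
$\Omega\prec1$, and so $\Delta\prec1/n$.
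\end{proposition}

\begin{proof}
Let $c_0$ be a small constant, and suppose first that $r\le c_0/\sqrt n$. The band $\{0\le q\le r^2\}$ of $\ptl B(x,r)$ has area $O(Ar\sqrt n)$. So Lemma~\ref{lem:model} gives $|rB|-2v\lesssim r\sqrt n\,|rB|$. The function $\Gamma(\xi)=|C\cap(C+\xi)|$ is convex along rays from the origin, and $\int_{rB}\Gamma=\int_CF$. Assume $0\in C$, and differentiate this identity under dilations of $C$. As $F>v$ on $C$,
\begin{align*}
m\int_{rB}(|C|-\Gamma)&\le\int_{rB}\big(n(|C|-\Gamma)+\xi\cdot\nabla\Gamma\big)\\
&=\int_{\ptl C}(|rB|-2F)\,y\cdot\nu_C\lesssim n|C|\,r\sqrt n\,|rB|.
\end{align*}
By log-concavity, $\Gamma(\xi)\le|C|\exp(-\|\xi\|_*)$ for the norm $\|\xi\|_*=\frac1{2|C|}\int_{\ptl C}|\xi\cdot\nu_C|$. Hence the median of this norm on $rB$ is $O(r\sqrt n)$. By Borell's lemma so is its mean, which says that $|\ptl C|\lesssim n|C|$. By convexity of $K$, for every point $y$ and unit vector $a$,
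\begin{equation}\label{flux}
\int_{\ptl K\cap B(y,r)}(\nu\cdot a)_+\le|B^m|r^m .
\end{equation}
Since $-\nabla F(x)=\int_{\ptl C\cap B(x,r)}\nu_C$, we get $\int_{\ptl K}|\nabla F|\le|B^m|r^m|\ptl C|$. But $|\nabla F|\gtrsim Ae/r\succ|B^m|r^m$, so $\Omega\prec1$.

Suppose now that $r\ge c_0/\sqrt n$. Define the $1$-Lipschitz function $t(x)$ on $\rr^n$ by $|C\cap B(x,t(x))|=v$, and let $S_x=C\cap\ptl B(x,t(x))$. Then $|S_x|\ge A$, and $\nabla t$ is the mean of $(x-y)/t$ over $S_x$. For a unit vector $a$, the map $x\mapsto x-t(x)a$ is monotone on lines parallel to $a$ and has Jacobian $1-\nabla t\cdot a$. Integrate this Jacobian over the preimage of $C$, and then over $a$:
\begin{equation}\label{sweep}
\int_{\rr^n}t^{-m}|S_x|(1-|\nabla t|^2)\,dx\le|\esf^m||C|.
\end{equation}
Let $\eps=r/\sqrt n$ and $r\le t\le r(1+\eps)$. Then $|\nabla t|$ is at most the mean height of the cap of $\esf^m$ with area $At^{-m}$. For $t=r$ this cap starts at height $\rho$. Above this height, the density of the height function decays at an exponential rate $\gtrsim n\rho R^2$. Hence
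\[
|\nabla t|\le\rho':=\rho(1+O(\eps/r^2)),\qquad \rho'\approx\rho,\qquad 1-\rho'^2\gtrsim R^{-2}.
\]
So the sublevel set $K_t$ of the function $t(x)$ contains $K+\frac{t-r}{\rho'}B$. The Brunn--Minkowski inequality for the area gives
\[
|\ptl K_t|\ge\sqrt\Omega\,|\esf^m|\Big(R+\frac{t-r}{\rho'}\Big)^m\gtrsim\sqrt\Omega\,|\esf^m|(t/\rho)^m,
\]
where we used $n\eps^2/r^2=1$. By \eqref{sweep} and the coarea formula, $|C|\gtrsim\sqrt\Omega\,A\eps/(R\rho^m)\approx\sqrt\Omega\,|B|$.
\end{proof}

The second step below adapts the transport argument of Gromov and of Figalli, Maggi and Pratelli \cite{FMP}. The use of marginals in the first step, and of the Cheeger constant in the second, is in the spirit of Eldan and Klartag \cite{EK}.

\begin{proposition}\label{prp:shape}
Let $s=x\cdot\nu$ and $\zeta=z/R$. For a suitable choice of the origin in $C$,
\[
\av{\Xi(\sqrt n|\zeta|)}\prec n\Delta,\qquad |\av s/R-1|\prec\Delta,\qquad \big\langle(s/R-1)\mathbf 1_{\{s/R-1\ge\ell/n\}}\big\rangle\prec\Delta .
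\]
\end{proposition}

\begin{proof}
Put $\D=\av{\Xi(\sqrt n|\zeta|)}/n$. We start with the origin at the barycenter of $K$.

\emph{Step 1.} Formula \eqref{div} for the component $z^\perp$ of $x$ orthogonal to $\theta$ is the Minkowski type identity
\begin{equation}\label{mink}
\av{sH}/R=\av\beta+\av{\beta Z\cdot Wz^\perp}/m .
\end{equation}
By Lemma~\ref{lem:Y}, $|Z\cdot Wz^\perp|/m\prec|\zeta|\min\{|Z|,1/n\}$. Also $\diam K\lesssim\sqrt n\,V_1\prec\sqrt n\,R$ and $H\le2$. Thus $\av s\gtrsim R$, and $|K|=\Omega R^m\av s|B|\gtrsim|RB|$. On the other hand, $|\frac12(K+RB)|\prec|RB|$ by Theorem~\ref{thm:curv}. Let $f_1$, $f_2$ be the areas of the sections of $K$ and $RB$ orthogonal to a given direction. The Brunn--Minkowski inequality gives
\[
|\tfrac12(K+RB)|\ge\tfrac12\sqrt{f_2(0)}\int\sqrt{f_1}\ge\tfrac12|K|\sqrt{f_2(0)/\max f_1}.
\]
So $\max f_1/|K|\succ\sqrt n/R$. As $f_1$ is log-concave, this gives $\|\Cov K\|\prec R^2/n$, and (c) yields $\Ch(K)\succ\sqrt n/R$.

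Define $R_K$ and the isoperimetric deficit $D\ge0$ by $|K|=|R_KB|$ and $1+D=R_K/\av s$. Then $D\lesssim1$ and $(R_K/R)^m=\Omega/(1+D)$, so that
\begin{equation}\label{RK}
|R_K/R-1|\lesssim\Delta+D/n .
\end{equation}

\emph{Step 2: $\D\prec D+\Delta$.} Rescale for the moment so that $R_K=1$. Let $\Psi:K\to B$ be the Brenier map, which is smooth in the interior and continuous up to the boundary \cite{Ca}. Its derivative is symmetric and positive with determinant one. So $\Xi(\|D\Psi-I\|_2)\lesssim\divv\Psi-n$, and
\[
\int_K(\divv\Psi-n)+\int_{\ptl K}(1-\Psi\cdot\nu)=n|K|D.
\]
By (c), the function $f=\Xi(\sqrt n|\Psi(y)-y|)$ has mean $\tO(nD)$ on $K$. Moreover $f\prec n$ and $|\nabla f|\lesssim\sqrt n(f+\divv\Psi-n)$. Therefore
\[
\int_{\ptl K}f=\int_K\divv(f\Psi)+\int_{\ptl K}f\,(1-\Psi\cdot\nu)\prec n^2|K|D.
\]
As $|\Psi-\nu|^2\le2(1-\Psi\cdot\nu)$, we get $\av{\Xi(\sqrt n|x/R_K-\nu|)}\prec nD$. The claim follows from \eqref{RK} and Lemma~\ref{lem:Z}.

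\emph{Step 3.} This step holds for any origin in $\intt K$. For $y\in K$, let $x\in\ptl K$ be the point on the ray through $y$, and put $f(y)=\log(|x|/R)$. Let $M$ be the median of $f$ on $K$. It is bounded from below, since $|K|\gtrsim|RB|$. If $y$ is uniform, then $x$ has density $s/\av s$ with respect to $\av\cdot$. Also $|\nabla f|=|x^T|/(s|y|)$, where the tangential part of $x$ satisfies $|x^T|\lesssim R(|\zeta|+|Z|)$. Note that $|\zeta|\gtrsim1$ where $s<R/2$. Applying (c) to $\sqrt nR\,(f-M)_+$, we obtain
\begin{equation}\label{rad}
\Big\langle\frac sR\,\Xi(n(f-M)_+)\Big\rangle\prec\Big\langle\frac sR\,\Xi\Big(\frac{\sqrt n|x^T|}s\Big)\Big\rangle\prec n(\D+\Delta).
\end{equation}

\emph{Step 4: $D\prec\Delta$.} Since $\tr\Cov K\prec R^2$, we have $\exp M\prec1$. So \eqref{rad} gives $\av{(s/R)\mathbf 1_{\{s>\ell R\}}}\prec\D+\Delta$. By \eqref{mink},
\[
1-\av s/R\le\av{(s/R)(H-1)}+\tO\big(\av{|Z|^2+|\zeta|\min\{|Z|,1/n\}}\big).
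\]
On $\{s>\ell R\}$ we use $(H-1)_++|d|\prec\eta$. Elsewhere we use $H-1=\chi d+\tO(g)$. We also have $|s/R-1|\lesssim|\zeta|+|Z|^2$ and $|d|\lesssim 1/n$. For any function with $0\le f_1\lesssim1/n$,
\[
\av{|\zeta|f_1}\lesssim(\D\av{f_1^2})^{1/2}+\D/\sqrt n.
\]
With Lemmas~\ref{lem:d} and \ref{lem:Z} and \eqref{RK}, we conclude that $D\prec\Delta+\sqrt{\D\Delta}+\eta\D$. By Step~2, $D+\D\prec\Delta$. This proves the first two claims for the present origin. It also gives $\av{|\zeta|}\lesssim\sqrt\D+\sqrt n\D\prec\sqrt\Delta$.

\emph{Step 5.} The point $\av b$ lies in $C$. Since $b=z+(R-e)\theta$ and $\av\nu=0$,
\[
|\av b|/R\lesssim\av{|\zeta|+|Z|+u+|d|}\prec\sqrt\Delta .
\]
So the first two claims remain true when we move the origin to $\av b$. For this origin, consider $f_2=(|x|/R_K)^n$ as a function on $\esf^m$, with the uniform probability. It has mean $1$, and $\int|\nabla f_2|=n\av{|x^T|}/\av s\prec\sqrt n$. For $a\ge1$, the spherical isoperimetric inequality gives $\int|\nabla f_2|\gtrsim\sqrt{na}\int(f_2-\exp a)_+$. Thus the median of $\log f_2$ for the measure with density $f_2$ is at most $\tO(1)$. This means that $M\le\tO(1/n)$. Since $s/R-1\le(s/R)f$, the third claim follows from \eqref{rad}.
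\end{proof}

\section{The isoperimetric profile for small volumes}

\begin{theorem}\label{thm:small}
If \eqref{hyp} holds and $R\le n^{1/2-\kappa}$, then $C$ is a ball.
\end{theorem}

\begin{proof}
Take the origin of Proposition~\ref{prp:shape}, so that $y\cdot\nu_C\ge0$ on $\ptl C$. For $x\in\ptl K$ let
\[
J^+=\int_{\ptl C\cap B(x,r)}\frac{(\nu\cdot y)_+}{|y|}\,y\cdot\nu_C,\qquad J_0=|B^m|\rho^m .
\]
By \eqref{flux} and Fubini's theorem, $\int_{\ptl K}J^+\le|B^m|r^m\,n|C|$. As $|C|=|B|$, this means
\begin{equation}\label{upper}
\av{J^+}/J_0\le1/\Omega .
\end{equation}
Put $\alpha=A_1/J_0\approx R$ and $\alpha'=nve_0/J_0\approx r^2$. Call $x$ \emph{good} if $\chi=1$, $\La\le2$, $|z|\le1/10$ and $\alpha|s-R|\le2$. We claim that at good points
\begin{equation}\label{lower}
J^+/J_0\ge1+\alpha(s-R)+\alpha'd-\tO(|z|^2+R^2g+r^4d^2).
\end{equation}
Let $\psi=2/(1+|y|^2)\le1/|y|$ and $f=\psi\,\nu\cdot y$. Then $J^+\ge J:=\int_{\ptl C\cap B(x,r)}f\,y\cdot\nu_C$. Let $J_1$ be the same integral for $B(z,1)$ instead of $C$. On $\ptl B(z,1)$ we have $\psi\,y\cdot(y-z)=1-\psi|z|^2/2$. Hence
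\[
J_1/J_0=\beta+\alpha\,z\cdot\nu+O(|z|^2)=1+\alpha(s-R)+O(|z|^2+R^2|Z|^2).
\]
By the divergence theorem,
\begin{equation}\label{JJ}
J-J_1=v\,\mu\big((m+\psi)f\big)-v\la_0\,\mu_S\big(f\,(q-p\,z\cdot\theta+z\cdot\tau)\big).
\end{equation}
Here $v/J_0\approx Rh$, and
\begin{gather*}
Rf=\psi\,\big(\beta(1+q+k)+R\,z\cdot\nu+\beta R\,Z\cdot\tau\big),\\
1/\psi=1+q+z\cdot\tau+(z\cdot\theta)(1+q+k)/R+|z|^2/2 .
\end{gather*}
At good points $|R\,z\cdot\nu|+R|Z|\lesssim1$. It follows that
\[
R(m+\psi)f/n=c_1+c_2k+O\big((1+k)(|q|+|z\cdot\tau|+|z|k/R)+R|Z\cdot\tau|\big),
\]
where $c_1$ and $c_2=1+O(|z|+|Z|^2)$ do not depend on $y$. By Lemma~\ref{lem:mom}, the first term of \eqref{JJ} divided by $J_0$ equals
\[
c_2\alpha'd+\tO\big(Re_0g+|z|e_0\de+|z|\kb\vt/R+R|Z|e_0\de\big),
\]
and $\kb\vt/R\lesssim R\de$. On the sphere, $Rf$ is bounded, and equals a constant plus $O(|q|+|z\cdot\tau|+R|Z\cdot\tau|)$. Moreover $p=(r^2-q)/R$, and $h\la_0\mu_S$ is a bounded multiple of $\sigma$. So the second term of \eqref{JJ} divided by $J_0$ is $\tO(Rg+|z|\de)$. This proves \eqref{lower}.

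At the other points we use $J^+\ge0$. As $\alpha'|d|=o(1)$, the expression $1+\alpha(s-R)+\alpha'\chi d$ is negative where $\alpha(s-R)<-2$. By Proposition~\ref{prp:shape}, the set $\{\alpha(s-R)>2\}$ contributes $\tO(R^2\Delta)$ to its average. At the remaining points that are not good, the expression is bounded, and one of $\chi<1$, $\La>2$, $|z|>1/10$ holds. The first two conditions imply $g\succ\eta/R^2$. For the third, Proposition~\ref{prp:shape} gives $\av{\min\{|z|^2,1\}}\prec R\sqrt n\,\Delta$. We now average, using Lemma~\ref{lem:d}, Theorem~\ref{thm:curv} and \eqref{upper}:
\[
\frac{\Omega-1}\Omega\prec\Big(R\sqrt n+\frac{R^2}\eta\Big)\Delta\lesssim\eta^2(\Omega-1).
\]
Since $1\le\Omega\prec1$, this forces $\Omega=1$. Then $\Delta=0$, so $z=0$ and $u=0$ almost everywhere. Hence $K=RB$, and $C$ coincides with $B$ in the shell $\{R-r<|y|<R+r\}$. This shell contains $\ptl B$, so $C=B$ by convexity.
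\end{proof}

\section{The isoperimetric profile for large volumes}

We now assume $n^{1/2-\kappa}\le R\le\infty$, and the notation of Sections~3--6 is released. We write $a\ll b$ if $a\lesssim n^{c\kappa}b$, with $c$ an absolute constant independent of $\kappa$.

Let $f$ be the density of a coordinate of a uniform point $\theta\in\esf^m$. Put $f_0=f(1/R)\ge\exp(-O(n^{2\kappa}))$ and $s_0=n^{-1/2-2\kappa}$. Write $y=\vr u$ with $|u|=1$, and let
\[
\gamma(\vr)=\frac{1+\vr^2}{2R\vr}\ \text{ for }\vr\le1,\qquad \gamma(\vr)=\frac1R\ \text{ for }\vr\ge1 .
\]
Our competitors are the sets $C\cap\{u\cdot\theta>\gamma(\vr)+s\}$, with $|s|\le s_0$. Their volumes and perimeters are the integrals over $C$ of
\begin{equation}\label{ker}
\mathbf 1_{\{u\cdot\theta>\gamma+s\}}\quad\text{and}\quad w\,\de_0(u\cdot\theta-\gamma-s),\qquad w=\Big(\frac{1-(\gamma+s)^2}{\vr^2}+\gamma'^2\Big)^{1/2}.
\end{equation}
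For $C=B$, call these integrals $|B|V_0(s)$ and $|B|P_0(s)$. For $s=0$ the set is then isoperimetric, with mean curvature $H_0=m/r\ll\sqrt n$. Averaging \eqref{ker} over $\theta$, we find
\begin{equation}\label{ball}
\begin{gathered}
A\approx|B|f_0\gtrsim\sqrt n\,v,\qquad v/|B|\ge\exp(-O(n^{2\kappa})),\qquad -V_0'\approx f_0,\\
(P_0-H_0V_0)'(0)=0,\qquad |(P_0-H_0V_0)''|\ll nf_0 .
\end{gathered}
\end{equation}

\begin{proposition}\label{prp:large}
Let $\kappa$ be small enough. Let $C$ be a convex body with $|C|=|B|$ and $\|\Cov C\|\le2n^{8\kappa-1}$. Put the origin at the point $o$ minimizing $\int_C|y-o|\,dy$, and let
\[
\G=\frac1{|B|}\int_{C\triangle B}\min\{1,|\vr-1|\}\,dy .
\]
Then $\min\{I_C(v),A\}\le A(1-c\G)$ for an absolute constant $c>0$. Moreover $\|\Cov C\|\prec\G+1/n$.
\end{proposition}

\begin{proof}
The origin is interior to $C$, and $\int_Cu\,dy=0$. We have $\diam C\lesssim n$, and $\|\Cov C\|\gtrsim1/n$ because $|C|=|B|$. The barycenter has norm at most $\|\Cov C\|^{1/2}\log^2n$. Otherwise the exponential tails of linear functions would make $\int_Cu\,dy$ positive in its direction. Also $|C\cap\frac12B|\le2^{-n}|C|$. Hence, for $t_0=n^{-1/2+8\kappa}$ and every unit vector $a$,
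\begin{equation}\label{tail}
|C\cap\{|u\cdot a|>t_0\}|\le\exp(-n^{3\kappa})|C| .
\end{equation}
Let $g$ be the $n$-th power of the radial function of $C$. It is a probability density with respect to the uniform probability on $\esf^m$. Integration along rays gives
\begin{equation}\label{rays}
\begin{gathered}
\int\Xi(|g-1|)\lesssim n\G,\qquad \int g\log g\prec n\G,\\
\int_{B\setminus C}(1-\vr)^2\,dy\lesssim|B|\G/n,\qquad |\tfrac12B\setminus C|\lesssim n2^{-n}|B|\G .
\end{gathered}
\end{equation}
We use twice the entropy inequality $\int g\phi\le\int g\log g+\log\int\exp\phi$. With $\phi=n(u\cdot a)^2/4$ it gives $\int g\,(u\cdot a)^2\prec\G+1/n$. If $\G$ is smaller than a suitable constant, then $\vr\le2$ on most of $C$, and (d) gives the last claim of the proposition. Otherwise that claim is trivial. Next, the traceless matrix $Q=\int(g-1)\,u\otimes u$ has $\|Q\|\ll1/n$, by \eqref{tail}. Take $\phi=\eps n^2\,u\cdot Qu$, with $1/\eps\ll1$ chosen so that $\eps$ and $\eps n\|Q\|$ are small. Then $\log\int\exp\phi\lesssim\eps^2n^2\|Q\|_2^2$, and so
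\begin{equation}\label{Q}
\|Q\|_2^2\ll\G/n .
\end{equation}

Let $\varpi=|B|^{-1}(\mathbf 1_C-\mathbf 1_B)\mathbf 1_{\{\vr\ge1/2\}}dy$, and let $V_1(\theta,s)$, $P_1(\theta,s)$ be the integrals of \eqref{ker} against $\varpi$. After division by $|B|$, our competitor has volume $V_0+V_1+O(n2^{-n}\G)$ and perimeter at most $P_0+P_1$.

At $s=0$, the average of $P_1-H_0V_1$ over $\theta$ is $\int\Psi\,d\varpi$, where $\Psi(\vr)=f(\gamma)w-H_0\int_\gamma^1f$. For $\vr\ge1$ we have $\Psi(1)-\Psi(\vr)\approx f_0(1-1/\vr)$. For $\frac12\le\vr\le1$ we have $\gamma-1/R=(1-\vr)^2/(2R\vr)$, and so
\[
\Psi(\vr)-\Psi(1)\ge f_0\big(\tfrac12(1-\vr)-O(n^{2\kappa})(1-\vr)^2\big).
\]
By \eqref{rays} it follows that
\begin{equation}\label{gain}
\E_\theta(P_1-H_0V_1)(\theta,0)\le-cf_0\G .
\end{equation}

To adjust the volume we shall prove that, for $j=0,1,2$ and $|s|\le s_0$,
\begin{equation}\label{L2}
\E_\theta|\ptl_s^jV_1|^2\ll n^{j-1}f_0^2\,n^{-1/2}\G,\qquad \E_\theta|\ptl_s^jP_1|^2\ll n^jf_0^2\,\G .
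\end{equation}
If $u\cdot u'=t$, the pair $(u\cdot\theta,u'\cdot\theta)$ has density
\[
\frac{n-2}{2\pi\sqrt{1-t^2}}\Big(1-\frac{a^2+a'^2-2taa'}{1-t^2}\Big)_+^{(n-4)/2}.
\]
So $n^{1-j}f_0^{-2}\E_\theta|\ptl^j_sV_1|^2=\iint\mathcal K(\gamma(\vr)+s,\gamma(\vr')+s,t)\,d\varpi\,d\varpi$. Here $\mathcal K$ is a normalized derivative of this density or, for $j=0$, a normalized tail integral. For $|t|\le t_0$ and the relevant $a,a'$, the derivatives of $\mathcal K$ of order at most $3$ in $(\sqrt na,\sqrt na',t)$ are $\ll1$. For all $t$, we have $|\mathcal K|\le\exp(O(n^{2\kappa}))(1-t^2)^{-O(1)}$. Hence $\mathcal K$ is its Taylor polynomial of degree two in $t$, plus an error $\ll n^{-3/2}$, plus an error bounded by
\[
\mathcal K_1(t)=\exp(O(n^{2\kappa}))(1-t^2)^{-O(1)}\mathbf 1_{\{|t|>t_0\}} .
\]
We estimate the three contributions. In the polynomial, we may replace $\gamma$ by $1/R$ and $\varpi$ by $(g-1)\,du$ at a cost $\ll\G/n$, by \eqref{rays}. The terms of degrees zero and one then vanish, and that of degree two is bounded by \eqref{Q}. The second contribution is $\ll n^{-3/2}\|g-1\|_{L^1}^2\lesssim n^{-1/2}\G$.

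For the third, observe that the fraction of $C$ within distance $\eps$ of a line is at most $n^{O(1)}\eps^m$. With \eqref{tail} and the Cauchy--Schwarz inequality, this gives
\[
\sup_u\int\mathcal K_1(u\cdot u')(1+g(u'))\,du'\le n^{-10}.
\]
Split $|g-1|$ into its parts on $\{g\le2\}$ and $\{g>2\}$. The squared $L^2$ norm of the first and the $L^1$ norm of the second are $O(n\G)$. We use Schur's test for the product of the first part with itself, and the last display for the other products. The third contribution is then $O(n^{-9}\G)$. This proves \eqref{L2} for $V_1$.

For $P_1$ we argue in the same way, but expand only to degree one, with an error $\ll1/n$. In the polynomial we also replace $w$ and its $s$-derivatives by their values at $\vr=1$, at a cost $\ll\G$. This completes the proof of \eqref{L2}.

Define, with suprema over $|s|\le s_0$,
\[
M_1=\frac{\sqrt n}{f_0}\sup|V_1|+2^{-n/2}\G,\qquad M_2=M_1+\frac1{f_0}\sup\Big(|P_1|+\frac{|\ptl_sP_1|}{\sqrt n}+|\ptl_sV_1|\Big).
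\]
By \eqref{L2} and Sobolev's inequality in $s$, we have $\E_\theta M_1^2\ll n^{-1/2}\G$ and $\E_\theta M_2^2\ll\G$. If $M_1\le c\sqrt n\,s_0$, there is $s=O(M_1/\sqrt n)$ for which the competitor has volume exactly $v$. Then \eqref{ball} gives
\[
\frac{\min\{I_C(v),A\}-A}{|B|}\le(P_1-H_0V_1)(\theta,0)+n^{O(\kappa)}f_0M_1M_2 .
\]
If $M_1>c\sqrt n\,s_0$ this also holds, since the right-hand side is then non-negative. Average over $\theta$ and use \eqref{gain}. The error is $n^{O(\kappa)-1/4}f_0\G$, and we fix $\kappa$ so that this exponent is negative.
\end{proof}

\begin{theorem}\label{thm:large}
If \eqref{hyp} holds and $R\ge n^{1/2-\kappa}$, then $C$ is a ball.
\end{theorem}

\begin{proof}
Let $\sigma_1^2\ge\sigma_2^2\ge\dots$ be the eigenvalues of $\Cov C$, and let $\eps=v/|C|$. The marginal of the uniform probability of $C$ on the first $j$ principal axes is log-concave, with density at most $O(j)^{j/2}/(\sigma_1\cdots\sigma_j)$. Consider the ball of measure $\eps$ centered at a maximum of this density. Its radius $t$ satisfies $t^j\ge\exp(-O(j))\,\eps\,\sigma_1\cdots\sigma_j$. The density decreases along rays from the center, so the cylinder over this ball has perimeter at most $jv/t$ in $C$. By \eqref{hyp} and \eqref{ball}, $t\lesssim j/\sqrt n$. Hence
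\[
\prod_{i\le j}\sqrt n\,\sigma_i\le O(j)^j/\eps .
\]
Now let $j$ be the number of $\sigma_i$ larger than $\sigma_*=n^{4\kappa-1/2}$. Since $\log(1/\eps)\lesssim n^{2\kappa}$, the inequality above shows first that $j<\lceil n^{2\kappa}\rceil$, and then that $\prod_{i\le j}(\sigma_i/\sigma_*)\le1/\eps$.

Suppose that $j\ge1$. Contract the first $j$ axes by the factors $\sigma_*/\sigma_i$, and dilate the result so as to restore the volume. We obtain a body $C'$ as the image of $C$ under a linear map with determinant one and norm at most $\eps^{-1/n}=1+O(n^{2\kappa-1})$. Hence $I_{C'}(v)\ge A(1-O(n^{2\kappa-1}))$, and $\sigma_*^2\le\|\Cov C'\|\le2\sigma_*^2$. Proposition~\ref{prp:large} for $C'$ gives $\G\lesssim n^{2\kappa-1}$ and $n^{8\kappa-1}\prec\G+1/n$, a contradiction.

So $j=0$, and Proposition~\ref{prp:large} applies to $C$. It gives $\G=0$, that is, $C=B$.
\end{proof}

Theorems~\ref{thm:small} and \ref{thm:large} cover all $0<v\le|B|/2$, and the lower bounds required on $n$ depend only on the absolute constant $\kappa$. This proves Theorem~\ref{main}.

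\end{document}
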